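\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SBr}{SBr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
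\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\bar}{\overline}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title[Monodromy of linear systems in arbitrary characteristic]{Monodromy of sufficiently ample linear systems on surfaces in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective surface in characteristic $p$, not assumed to lift to characteristic zero. We prove that the monodromy of a sufficiently ample linear system on $X$, taken in the tame fundamental group of the moduli space of curves, is the full stabilizer of the spin structure coming from the adjoint bundle if and only if the prime-to-$p$ fundamental group of $X$ is trivial. This follows from a criterion at each level of ramification, valid in every characteristic, including $0$ and $2$. We deduce consequences for Tate modules, Hurwitz spaces, and curves over finite fields.
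\end{abstract}
\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p\ge0$. Let $X$ be a smooth connected projective surface over $k$, let $L$ be a very ample line bundle, and let $U_L\subset|L|$ parameterize the smooth members, of genus $g$. When $k=\C$, this family has a monodromy group in the mapping class group $\Mod(E)$ of a fiber. Banerjee and Salter \cite{BS25} computed it for $X$ simply connected and $L$ sufficiently ample: it is the $r$-spin mapping class group attached to a maximal root of $\omega_X\otimes L$. In this paper we treat the problem over an arbitrary $k$, and find exactly which surfaces have monodromy of this kind.

The role of $\Mod(E)$ is played by the fundamental group of the moduli stack $M_{g,k}$. For $n\ge1$ invertible in $k$, let $\Pi_g(n)$ be the quotient of $\pi_1(M_{g,k})$ classifying the finite \'etale covers whose ramification indices along the Deligne--Mumford boundary divide $n$. The inverse limit over $n$ is the \emph{tame fundamental group} $\Pi_g$. Over $\C$, the group $\Pi_g(n)$ is the profinite completion of $\Mod(E)$ modulo $n$th powers of Dehn twists. In general it is a quotient of this completion. It acts on the $n$-torsion of the Jacobian, on the set of $r$-spin structures for $r\mid n$, and on the set of \'etale $G$-covers of the curve for every finite group $G$ of exponent dividing $n$. We write $\Pi_g(n)[\phi]$ for the stabilizer of a spin structure $\phi$, and
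\[
\Gamma_L(n)\le\Pi_g(n)
\]
for the image of $\pi_1(U_L)$.

\begin{maintheorem}\label{thm:main}
Suppose that $L=L_1\otimes L_2$, where
\begin{enumerate}
\item $L_1$ is $6$-jet ample ($7$-jet ample if $p=5$),
\item $L_2$ is very ample.
\end{enumerate}
Let $n$ be invertible in $k$. Let $r$ be the largest divisor of $n$ for which $\omega_X\otimes L$ has an $r$th root, and let $\phi$ be the $r$-spin structure induced by such a root. Then
\[
\Gamma_L(n)=\Pi_g(n)[\phi]
\]
if and only if $\pi_1(X)$ has no nontrivial finite quotient of exponent dividing $n$.
\end{maintheorem}

Taking the limit over $n$ gives the following.

\begin{maintheorem}\label{thm:tame}
Let $p>0$, let $L$ be as in Theorem~\ref{thm:main}, and let $\phi$ be induced by a root of $\omega_X\otimes L$ of the largest order prime to $p$. The image of $\pi_1(U_L)$ in $\Pi_g$ is the stabilizer of $\phi$ if and only if $X$ has no nontrivial connected \'etale Galois cover of degree prime to $p$.
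\end{maintheorem}

\begin{remark}[Jet ampleness]
A line bundle is \emph{$j$-jet ample} if its global sections surject onto its quotient by $\fm_{x_1}^{j_1}\cdots\fm_{x_s}^{j_s}$, for all distinct points $x_i$ and all $j_i$ with sum $j+1$. Very ample means $1$-jet ample, and the orders add under tensor product \cite{BeS}. So the theorems apply to all large powers of an ample bundle. For $p\ne5$ our hypothesis on $L$ is that of \cite{BS25}. It does not depend on $n$.
\end{remark}

\begin{remark}[Why not lift?]
Many surfaces in characteristic $p$ have no lift to characteristic zero, so these results cannot be obtained by specializing the complex theorem. Theorem~\ref{thm:tame} applies, for instance, to the non-liftable surfaces of Serre and Mumford, whose fundamental groups are $p$-groups \cite{Ill}.
\end{remark}

\begin{remark}[The fundamental group]
Over $\C$, the monodromy must preserve the kernel of $\pi_1(E)\to\pi_1(X)$; this is Banerjee's obstruction \cite{Ban24}. Theorem~\ref{thm:main} identifies the levels at which the obstruction is felt, and so it has content for complex surfaces that are not simply connected. If $n$ is a power of a prime $\ell$, the condition on $X$ is just $H^1(X,\Z/\ell)=0$.
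\end{remark}

\begin{remark}[What is not proved]
We say nothing about wildly ramified covers, or about the $p$-torsion of the Jacobian. We do not compute $\Gamma_L(n)$ when the condition on $\pi_1(X)$ fails. Our statements are profinite, so they do not recover the discrete theorem of \cite{BS25}.
\end{remark}

In the corollaries, $L$ is as in Theorem~\ref{thm:main}.

\para{Corollary: Tate modules} The abelian part of the theorem determines the integral $\ell$-adic monodromy, with no lower bound on $\ell$.

\begin{corollary}\label{cor:tate}
Let $\ell\ne p$ be a prime with $H^1(X,\Z/\ell)=0$. The monodromy of $U_L$ on the $\ell$-adic Tate module of the Jacobian is $\Sp_{2g}(\Z_\ell)$, unless $\ell=2$ and $\omega_X\otimes L$ is a square. In that case it is the stabilizer of the associated quadratic form on the $2$-torsion.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $n=\ell^a$ for all $a$. The image of an $r$-spin mapping class group in $\Sp_{2g}(\Z)$ is everything for $r$ odd, and is the stabilizer of the quadratic form for $r$ even \cite{Sal}.
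\end{proof}

\para{Corollary: Hurwitz spaces} The nonabelian part counts components of spaces of covers.

\begin{corollary}
Suppose the equivalent conditions of Theorem~\ref{thm:main} hold, and let $G$ be a finite group of exponent dividing $n$. The irreducible components of the space of connected \'etale $G$-covers of members of $U_L$ are in bijection with the orbits of the discrete group $\Mod(E)[\phi]$ on conjugacy classes of surjections $\pi_1(E)\to G$. Here $E$ is a closed topological surface of genus $g$.
\end{corollary}
\begin{proof}
The components are the orbits of $\Gamma_L(n)$, and $\Mod(E)[\phi]$ has dense image in $\Pi_g(n)[\phi]$ by Lemma~\ref{lem:dense}.
\end{proof}

\para{Corollary: curves over finite fields} When $r=1$, a random curve on $X$ over a large finite field has the same tame statistics as a random curve of its genus.

\begin{corollary}
Let $X$ and $L$ be defined over $\mathbb F_q$, and suppose that over $\bar{\mathbb F}_q$ the equivalent conditions of Theorem~\ref{thm:main} hold with $r=1$. Fix a Galois \'etale cover of $M_{g,\mathbb F_q}$ with boundary ramification indices dividing $n$. Then the distributions of Frobenius classes over $U_L(\mathbb F_{q^j})$ and over $M_g(\mathbb F_{q^j})$ differ by $O(q^{-j/2})$.
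\end{corollary}
\begin{proof}
The two families have the same geometric monodromy group, hence the same arithmetic monodromy group. Apply the Chebotarev theorem \cite[Chapter 9]{KS}.
\end{proof}

\para{Previous work} In characteristic $p$, the basic result is the theorem of Deligne \cite[4.4.1]{Del}: the monodromy of a Lefschetz pencil of curves is open in the symplectic group of its $\ell$-adic vanishing cohomology. Hall \cite{Hall} gave criteria for maximal monodromy modulo $\ell$; see \cite{RSV} for a recent application to surfaces. Achter and Pries \cite{AP} computed the integral monodromy of hyperelliptic and trielliptic curves, and Luo and Watanabe \cite{LW} have studied the symplectic monodromy of divisors in moduli spaces of curves. All of these concern the action on cohomology.

Over $\C$, the integral homological monodromy goes back to Janssen \cite{Jan}. The mapping class monodromy was found for toric surfaces in \cite{Sal}, for complete intersections in \cite{BS24}, and for simply connected surfaces in \cite{BS25}. For arbitrary complex surfaces, Banerjee \cite{Ban26} proved that it has dense orbits on character varieties of semisimple groups.

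Our main debt is to \cite{BS25}. From there we take the plan of smoothing a reducible curve $C\cup D$, the use of simple braids, the use of a singularity to supply a core, and the statement of the Main Lemma. Section~\ref{S:main} reworks \cite[Sections 7--8]{BS25} in the form needed here.

\para{Overview of the argument I: returning to a discrete group} Although $X$ need not lift, the moduli space of curves does. Given a finite quotient $Q$ of $\Pi_g(n)$, we pull the image of $\Gamma_L(n)$ back to a finite-index subgroup $\Gamma\le\Mod(E)$. We then find two families inside $|L|$ that make no reference to the global geometry of $X$. One consists of plane curves that bubble off at a singular point. The other consists of the fibers of a map $C\to\PP^1$. Both lift to characteristic zero without changing their monodromy, and so they give explicit elements of $\Gamma$. To compare them, we place the basepoint at a boundary point where they meet.

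\para{Overview II: the covering attached to $\Gamma$} In \cite{BS25}, simple connectivity enters through the fact that vanishing cycles normally generate $\pi_1(C)$. That fact has no discrete counterpart here, and we argue in the opposite direction. From $\Gamma$ alone we define a finite quotient $G_\Gamma$ of $\pi_1(C)$. If it is trivial, then $\Gamma$ is a spin mapping class group. A topological argument shows that its exponent divides $n$. In particular its order is prime to $p$, so it defines a cover in characteristic $p$, and we show that this cover descends to $X$.

\para{Organization of the paper} Sections~\ref{S:spin}--\ref{S:braids} are preparatory. Section~\ref{S:elements} constructs elements of $\Gamma$. Section~\ref{S:main} is purely topological; it defines $G_\Gamma$ and proves the Main Lemma. Section~\ref{S:proof} proves Theorem~\ref{thm:main}.

\section{Spin mapping class groups and their completions}\label{S:spin}

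\subsection{Framings and spin structures}
We follow the conventions of \cite{CS23} and \cite[Section 2]{BS25}. A framing of a surface, or an $r$-spin structure, is recorded by its winding number function $\phi$, with values in $\Z$ or $\Z/r$ on closed curves. Framings are taken relative to the boundary, so arcs have winding numbers as well. We have
\begin{equation}\label{eq:twist}
\phi(T_c(a))=\phi(a)+\langle a,c\rangle\,\phi(c),
\end{equation}
and the winding numbers of the oriented boundary components of a subsurface add up to its Euler characteristic. A simple closed curve is \emph{admissible} if it is nonseparating and has winding number zero. In genus at least $2$ there are nonseparating curves of every winding number, and there are pairs of admissible curves meeting once.

An \emph{assemblage} is a sequence of simple closed curves of the following kind. An initial segment consists of curves that pairwise meet at most once, whose intersection graph is a tree containing $E_6$, and whose regular neighborhood has genus at least $5$. Each later curve meets the subsurface built so far in a single arc, and enlarges it by a $1$-handle. The final subsurface has a framing that makes all these curves admissible.

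\begin{theorem}[{\cite[Theorem B]{CS23}, \cite[Lemma 3.21]{BS24}}]\label{thm:assemblage}
The twists about the curves of an assemblage on $S$ generate the framed mapping class group of $S$. If $S$ is the complement of finitely many disks in a closed surface $E$, their images generate an $r'$-spin mapping class group of $E$ for some $r'\ge1$.
\end{theorem}

\begin{theorem}[Portilla Cuadrado--Salter \cite{PS}]\label{thm:PS}
Let $F$ be the Milnor fiber of an ordinary plane curve singularity of multiplicity at least $5$, with its Hamiltonian framing $\phi_F$. The geometric monodromy group is $\Mod(F)[\phi_F]$. The vanishing cycles are exactly the admissible curves, and they form one orbit. Moreover $F$ is built from an assemblage of vanishing cycles.
\end{theorem}

The next lemma is essentially \cite[Lemma 2.18]{BS25}.

\begin{lemma}\label{lem:over}
Let $E$ be closed of genus at least $5$. Any subgroup $\Gamma\le\Mod(E)$ containing a spin mapping class group is itself a spin mapping class group.
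\end{lemma}
\begin{proof}
A spin mapping class group is generated by its admissible twists, and is transitive on nonseparating curves of given winding number \cite[Proposition 5.1, Lemma 5.8]{CS21}. Suppose $\Gamma\ge\Mod(E)[\phi']$, with $\phi'$ an $r'$-spin structure, and let $a$ be admissible. Then $\Gamma a$ consists of the nonseparating curves with winding number in some symmetric set $W\subset\Z/r'$, and $\Gamma$ contains the twists about them. Applying \eqref{eq:twist} to two such curves meeting once shows that $W$ is a subgroup. So $\Gamma a$ is the set of admissible curves for a reduction $\phi''$ of $\phi'$, and $\Gamma\ge\Mod(E)[\phi'']$.

Two spin structures of the same order differ by a cohomology class, and admissible curves span homology. So a spin structure is determined by its admissible curves, and $\Gamma$ fixes $\phi''$.
\end{proof}

\subsection{Twisted moduli}
Theorem~\ref{thm:main} is unaffected by extension of algebraically closed fields, so we take $k$ countable. Let $R$ be its ring of Witt vectors if $p>0$, and let $R=k$ if $p=0$. Fix an embedding $R\subset\C$.

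Let $\cM$ be the $n$th root stack of $\bar M_{g,R}$ along its boundary \cite{Chi}. Near a curve whose nodes have smoothing parameters $q_1,\dots,q_s$, it is obtained by adjoining the $q_i^{1/n}$ and taking the stack quotient by $\mu_n^s$. It is a smooth proper Deligne--Mumford stack over $R$. Abhyankar's lemma and purity \cite[X, XIII]{SGA1}, followed by the existence theorem for proper stacks \cite{Ols}, give
\[
\Pi_g(n)=\pi_1(\cM_k)=\pi_1(\cM).
\]
The orbifold fundamental group of $\cM(\C)$ is $\Mod(E)$ modulo $n$th powers of twists; see \cite{EF}. The factor $\mu_n$ attached to a node is generated by the twist about its vanishing cycle. The covers parameterizing $r$-spin structures with $r\mid n$, or $G$-torsors with $G$ finite of exponent dividing $n$, are finite \'etale over $M_{g,R}$. They extend to \'etale covers of $\cM$ because $n$th powers of twists act trivially on their fibers. The same holds with marked points.

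\begin{lemma}\label{lem:dense}
Let $\cS$ be a smooth connected Deligne--Mumford stack of finite type over $R$, with an $R$-point. Then the orbifold fundamental group of $\cS(\C)$ has dense image in $\pi_1(\cS)$.
\end{lemma}
\begin{proof}
A connected finite \'etale cover of $\cS$ is irreducible. It has an $R$-point, since $R$ is strictly henselian. So its generic fiber is geometrically connected.
\end{proof}

Let $Z$ be a smooth irreducible $k$-variety carrying a family of stable curves that is smooth over a dense open set $Z^\circ$. Let $Z^\sharp$ be the normalization of the closure of $Z^\circ$ in $Z\times_{\bar M_g}\cM$. For a scheme $Y\to Z$, put $Y^\sharp=(Y\times_ZZ^\sharp)_{\rm red}$.

\begin{lemma}\label{lem:sharp}\
\begin{enumerate}
\item The map $\pi_1(Z^\circ)\to\pi_1(Z^\sharp)$ is surjective.
\item If $Y$ is connected, then $Y^\sharp$ is connected and $\pi_1(Y^\sharp)\to\pi_1(Y)$ is surjective.
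\item Suppose that at $z\in Z$ the parameter of one node defines a smooth divisor along which no other node parameter vanishes identically. Then the stabilizer of $Z^\sharp$ above $z$ contains the factor $\mu_n$ of that node.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $Z^\sharp$ is normal. Its coarse space is finite and birational over $Z$, hence equal to $Z$. So $Z^\sharp\to Z$ is a universal homeomorphism, which gives (2). The stabilizer in (3) is the Galois group obtained by adjoining all the $q_i^{1/n}$ to the fraction field of the strict local ring at $z$. The inertia group of the given divisor is the stated factor.
\end{proof}

\section{Sections of line bundles}\label{S:sections}

Put $m=4$ if $p\ne5$, and $m=5$ if $p=5$. Then $p\nmid m+1$, the bundle $L_1$ is $(m+2)$-jet ample, and $L$ is $(m+3)$-jet ample. Put $d=L_1\cdot L_2$. Some section of $L_1$ vanishes to order exactly $m+2$ at a given point of a smooth member of $|L_2|$, so $d\ge m+2$.

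We will use the following standard fact. If a line bundle is $(j+1)$-jet ample, the strict transforms of its members with a $j$-fold point at a given point lie in a very ample system on the blowup. In particular they are connected.

\subsection{Plane tails}
Fix a point $o\in X$, local coordinates $u=(u_1,u_2)$, and trivializations of $L_1$ and $L_2$ near $o$. Let $V=H^0(L\otimes\fm_o^{m+1})$, and let $\cT$ be the affine space of polynomials $t=\sum t_Iu^I$ of degree at most $m$. For $|I|\le m$, choose a section $e_I$ of $L$ congruent to $u^I$ modulo $\fm_o^{m+1}$. To $(t,h,s)\in\cT_k\times V\times\mathbb A^1$ attach the section
\begin{equation}\label{eq:section}
h+\sum_I t_I\,s^{m+1-|I|}e_I .
\end{equation}
On $X\times\mathbb A^1$ this vanishes to order $m+1$ at $(o,0)$. Blow up that point and remove $m+1$ copies of the exceptional plane from the zero divisor. For $s\ne0$, we obtain an arbitrary member of $|L|$. For $s=0$ and $h$ with squarefree leading form $h_{m+1}$, we obtain the union of the strict transform of $\{h=0\}$ and the projective plane curve $h_{m+1}+t=0$, which we call the \emph{tail}. They meet at the $m+1$ points at infinity of the tail.

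Let $Z$ be the open set of triples $(t,h,s)$ whose curve is stable. Then $Z^\circ$ is the product of $\mathbb G_m$ with the cone over $U_L$. By Lemma~\ref{lem:sharp}(1), the image of $\pi_1(Z^\sharp)$ in $\Pi_g(n)$ is $\Gamma_L(n)$.

\subsection{The basepoint}
Choose $o$ on a smooth curve $D_0=\{g_0=0\}\in|L_2|$. Choose $C_0=\{f_0=0\}\in|L_1|$ with an ordinary $m$-fold point at $o$ and no branch tangent to $D_0$, which is smooth and transverse to $D_0$ elsewhere. This is possible in any characteristic by counting parameters, since sections of $L_1\otimes\fm_o^m$ have arbitrary $1$-jets at other points.

Let $\bar f,\bar g$ be the leading forms of $f_0,g_0$, and let $a$ be a general polynomial of degree less than $m$. Set
\[
z_0=(a\bar g,\ f_0g_0,\ 0).
\]
Its tail is the union of the smooth plane curve $\bar f+a=0$ and the line $\bar g=0$. Its curve $E_0$ has four smooth components and three kinds of nodes:
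\begin{itemize}
\item $m$ \emph{inner} nodes, where the line meets the plane curve;
\item $m+1$ \emph{neck} nodes, at infinity on the tail;
\item $d-m$ \emph{outer} nodes, at the points of $C_0\cap D_0$ other than $o$.
\end{itemize}
Since $d-m\ge2$, the curve is stable.

Choose sections $f_I$ of $L_1$ congruent to $u^I$ modulo $\fm_o^m$, and let $f_s=f_0+\sum a_Is^{m-|I|}f_I$. Writing $f_sg_0$ in the form \eqref{eq:section} gives a curve in $Z$ through $z_0$. Its general point is a transverse union $C\cup D_0$ with $C\in|L_1|$ smooth.

Choose a $k$-point of $Z^\sharp$ above $z_0$. Lift $E_0$ to $R$ keeping all its nodes, by lifting $\bar f,\bar g,a$ and the two pointed components outside the tail. The reduced pullback of $\cM$ to $R$ is an \'etale gerbe, so our $k$-point of $\cM$ lifts to an $R$-point above this curve. All fundamental groups will be based at these points.

Let $E$ be a smoothing of the resulting complex curve. The inner and outer nodes give curves $\Delta_1,\dots,\Delta_m$ and $\Delta_{m+1},\dots,\Delta_d$, which cut $E$ into two pieces $\tilde C$ and $\tilde D$. The neck nodes give the boundary of a subsurface $F\subset E$, the Milnor fiber of an ordinary $(m+1)$-fold point. It contains $\Delta_1,\dots,\Delta_m$ as vanishing cycles and misses the other $\Delta_i$. Both $F\cap\tilde C$ and $F\cap\tilde D$ are connected, and the first has genus at least $3$.

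Let $\Stab(\tilde C)\le\Mod(E)$ be the stabilizer of $\tilde C$. Collapsing the $\Delta_i$ to marked points $\mathbf x=\{x_1,\dots,x_d\}$ gives closed topological surfaces $C$ and $D$, and surjections from $\Stab(\tilde C)$ to $\Mod(C,\mathbf x)$ and $\Mod(D,\mathbf x)$. These last groups may permute the marked points.

\begin{convention}\label{conv}
Fix a finite quotient $Q$ of $\Pi_g(n)$ through which the action on $r$-spin structures factors. The map $\Mod(E)\to Q$ is surjective by Lemma~\ref{lem:dense}. We denote by $\Gamma\le\Mod(E)$ the preimage of the image of $\Gamma_L(n)$ in $Q$. It has finite index, and contains the $n$th power of every Dehn twist.
\end{convention}

\subsection{Pencils}
Call a map $\xi$ from a smooth curve to $\PP^1$ \emph{simple} if it is separable, each fiber contains at most one ramification point, and at such a point the index is $2$ and $d\xi$ vanishes to order $1$ (to order $2$ if $p=2$).

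\begin{lemma}\label{lem:pencils}\
\begin{enumerate}
\item There are a smooth $C\in|L_1|$ and a pencil in $|L_2|$, with smooth general member, that defines a simple map $C\to\PP^1$ of degree $d$. The same holds with $L_1$ and $L_2$ exchanged.
\item Let $D\in|L_2|$ be smooth and let $x\in D$. A general pencil in $|L_1|$ with base point $x$ has reduced base locus. Its members are integral, smooth at $x$, and smooth apart from at most one node. Its nodal members are transverse to $D$.
\item A general pencil in $|L|$ has reduced base locus and integral members.
\end{enumerate}
\end{lemma}
\begin{proof}
Pairs consisting of a member of $|L_2|$ and a singular point on it form a variety of dimension less than $\dim|L_2|$. So the rational function $\xi$ of a general pencil has finitely many critical points. A general $C$ avoids these and the base points.

At any other point, take coordinates $(\xi,z)$. A curve tangent there to a fiber has the form $\xi=a_0+a_2z^2+a_3z^3+\cdots$. Requiring tangency with $a_2=0$, or tangency with $a_3=0$, imposes three conditions on $C$, while the point has two parameters. Tangency to one fiber at two points imposes four conditions, with three parameters. The conditions are independent by jet ampleness, so $\xi|_C$ is simple for general $C$. With the roles exchanged, fix $D$ and the denominator of $\xi$, and vary the numerator. The same events impose two conditions with one parameter, or three conditions with two.

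For (2), the same count shows that each of the following has codimension at least $2$: a singularity other than a node, two singular points, a singular point on $D$, and a node together with a tangency to $D$. A member with a single node is irreducible, because its normalization is connected by the fact recalled above. Part (3) is the same.
\end{proof}

\section{Simple braid groups}\label{S:braids}

Let $S$ be a compact connected oriented surface with $d\ge3$ marked points. An \emph{arc} is an embedded path between two distinct marked points that avoids the others, and $\sigma_c$ is the half-twist about an arc $c$. The \emph{simple braid group} $\SBr(S)$ is the subgroup of the surface braid group $\Br(S)$ generated by all half-twists. It is normal. Together with the pushes of any one marked point around a generating set of $\pi_1(S)$, it generates $\Br(S)$.

This gives a transitivity principle. Suppose $\Br(S)$ is transitive on a set of objects, and that one of them is disjoint from a system of loops that are based at a marked point and generate $\pi_1(S)$. Then $\SBr(S)$ is transitive too. This applies to arcs, to disks containing fewer than $d$ marked points, and to pairs of disjoint paths from two given boundary points to marked points. Since pushes are pure, the pure simple braids are transitive on arcs with given endpoints.

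Generating sets like the following one are known; see \cite{QZ,BS24}. We include a proof of the version we use.

\begin{lemma}\label{lem:spine}
Let $S$ be closed. Suppose a collection of arcs forms a connected embedded graph that contains all the marked points and whose complement is a union of disks. Then their half-twists generate $\SBr(S)$.
\end{lemma}
\begin{proof}
We prove the statement for a regular neighborhood $S$ of the graph, by induction on the number of edges. This suffices, since arcs can be pushed off the complementary disks. For a tree it is a classical fact about the braid group of a disk.

Otherwise, remove an edge that lies in a cycle. Then $S$ is obtained from a smaller neighborhood $S'$ by attaching a handle, with cocore $\delta$. By induction our group contains $\SBr(S')$. By the transitivity principle, it then contains $\sigma_c$ for every arc $c$ crossing $\delta$ at most once.

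Suppose $c$ crosses $\delta$ at least twice, and let $x$ be a marked point that is not on $c$. Cut $S'$ along the segments of $c$ between consecutive crossings. The region containing $x$ borders one of these segments, and the two end segments of $c$ do not disconnect it. So we can join $x$ to that segment without meeting $c$ or $\delta$ elsewhere. Pulling $c$ along this path breaks it into two arcs ending at $x$, each with fewer crossings. Their half-twists generate a group containing $\sigma_c$, and induction on the number of crossings finishes the proof.
\end{proof}

\section{Construction of monodromy elements}\label{S:elements}

\subsection{Boundary twists}

\begin{lemma}\label{lem:Delta}
The group $\Gamma$ contains $T_{\Delta_1},\dots,T_{\Delta_d}$.
\end{lemma}
\begin{proof}
At $z_0$, the parameter of a neck node is a unit times $s$. Along $s=0$, the differential of the parameter of an inner node evaluates the variation of $h_{m+1}+t$ at that node. For an outer node it evaluates the variation of $h$. These linear forms are nonzero and pairwise non-proportional, because $V$ separates points of $X\setminus\{o\}$ and $\cT$ separates points of the plane. Apply Lemma~\ref{lem:sharp}(3).
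\end{proof}

\subsection{The core}

\begin{lemma}\label{lem:core}
The group $\Gamma$ contains the image of $\Mod(F)[\phi_F]$.
\end{lemma}
\begin{proof}
Let $\Phi=\bar f\bar g$, lifted to $R$. Let $\cT^\circ\subset\cT_R$ be the open set where the curve $\Phi+t=0$ has at worst nodes, and these impose independent conditions on $t$. It contains the base tail. Gluing these curves to the fixed part of $E_0$ outside the tail gives a map $\cT^\circ\to\bar M_{g,R}$.

Let $\cS$ be the reduced pullback of $\cM$ to $\cT^\circ$. It is a gerbe over the root stack $\cT'$ of $\cT^\circ$ along the discriminant. The group $A$ of this gerbe is the product of the factors $\mu_n$ of the neck and outer nodes. In particular $\cS$ is smooth over $R$. By Lemma~\ref{lem:dense} and Theorem~\ref{thm:PS}, the image of $\pi_1(\cS)$ in $Q$ is generated by the images of $A$ and of $\Mod(F)[\phi_F]$.

We claim that the smooth tails over $k$ already account for all of $\pi_1(\cT')$. Since $\Phi$ is squarefree over $k$ and $p\nmid m+1$, its partial derivatives have no common zero in $\PP^1_k$. Hence the critical scheme of $\Phi+t$ is finite and flat over $\cT_R$, and the discriminant is monic in the constant term of $t$. For general $t$ over $k$, a parameter count shows that the critical points are nondegenerate and have distinct values. Lift such a $t$ to $R$, and let only its constant term vary. The smooth tails on this line form a scheme $B$, the complement of disjoint sections in $\PP^1_R$.

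By the Zariski--van Kampen theorem, $\pi_1(B(\C))$ surjects onto the fundamental group of the space of smooth complex tails. So $\pi_1(B)\to\pi_1(\cT')$ is surjective by Lemma~\ref{lem:dense}. Also $\pi_1(B_k)\to\pi_1(B)$ is surjective, by tame specialization \cite[XIII.2]{SGA1}. This proves the claim.

Now map $Y=\cT^\circ_k$ to $Z$ by $t\mapsto(t,f_0g_0,0)$. The stack $Y^\sharp$ maps to $\cS$. By the claim and Lemma~\ref{lem:sharp}(2), applied to the locus of smooth tails, $\pi_1(Y^\sharp)$ surjects onto $\pi_1(\cT')$. So $\pi_1(Y^\sharp)$ and $A$ together generate $\pi_1(\cS)$. It follows that for each $f\in\Mod(F)[\phi_F]$ there is a multitwist $\tau$ about the neck and outer curves with $f\tau\in\Gamma$. By Lemma~\ref{lem:Delta},
\[
T_{f(\Delta_1)}=(f\tau)\,T_{\Delta_1}(f\tau)^{-1}\in\Gamma .
\]
These are all the admissible twists of $F$, and they generate $\Mod(F)[\phi_F]$.
\end{proof}

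\subsection{Simple braids}
Let $g_C,g_D$ be the genera of $C,D$. Let $\cM_\Delta$ be the reduced pullback of $\cM$ along the gluing map
\[
[(\bar M_{g_C,d}\times\bar M_{g_D,d})/S_d]\longrightarrow\bar M_g .
\]
Let $\cN_C$ be the $n$th root stack of $[\bar M_{g_C,d}/S_d]$ along its boundary. Both are smooth and proper over $R$. By Lemma~\ref{lem:dense}, the groups $\Stab(\tilde C)$ and $\Mod(C,\mathbf x)$ have dense image in $\pi_1(\cM_\Delta)$ and $\pi_1(\cN_C)$.

The projection $\cM_\Delta\to\cN_C$ is smooth and proper with connected geometric fibers. These fibers are $\mu_n^d$-gerbes over the root stack of $\bar M_{g_D,d}$. The homotopy exact sequence therefore gives
\begin{equation}\label{eq:kernel}
\ker\bigl(\pi_1(\cM_\Delta)\to\pi_1(\cN_C)\bigr)=\text{the closure of the image of }\Mod(\tilde D).
\end{equation}

Consider the triples $(f,g',s)$ such that $s\ne0$, the section $f$ of $L_1$ defines an irreducible curve with at most one node, the section $g'$ of $L_2$ defines a smooth curve, and the two curves are transverse. They form an irreducible variety, which maps to $Z$ through the section $fg'$. Attach to it the curve $s\mapsto f_sg_0$ through $z_0$, and call the resulting connected scheme $Y$. Its curves have $d$ distinguished nodes, so $Y^\sharp$ maps to $\cM_\Delta$. Let
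\[
\Theta\le\pi_1(\cM_\Delta)
\]
be the image of $\pi_1(Y^\sharp)$. It maps into $\Gamma_L(n)$.

\begin{lemma}\label{lem:braids}
The image of $\Gamma\cap\Stab(\tilde C)$ in $\Mod(C,\mathbf x)$ contains every simple braid. So does its image in $\Mod(D,\mathbf x)$.
\end{lemma}
\begin{proof}
The two arguments are the same, and we give the first. It is enough to show that the image of $\Theta$ in $\pi_1(\cN_C)$ contains the simple braids. Indeed, let $\tilde\beta\in\Stab(\tilde C)$ lift a simple braid. By \eqref{eq:kernel} there is then $\delta\in\Mod(\tilde D)$ such that $\delta\tilde\beta$ has the same image in $Q$ as an element of $\Theta$. So $\delta\tilde\beta\in\Gamma$.

The closure of the simple braids is normal in $\pi_1(\cN_C)$, so we are free to move the basepoint within $Y^\sharp$. Take the simple map $\xi$ of Lemma~\ref{lem:pencils}(1). A separable map from a curve to $\PP^1$ has torsion normal sheaf, so its deformations are unobstructed. Lift $\xi$, together with its source, to $R$. Let $B\subset\PP^1_R$ be the complement of the branch divisor. The fibers of $\xi$ define a map $B\to\cN_C$.

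Over $\C$, each branch value lies under a single ramification point, of index $2$. Disjoint paths from a base value to the branch values lift to arcs, which form a graph as in Lemma~\ref{lem:spine}. The local monodromies are the half-twists about these arcs. Hence the image of $\pi_1(B)$ is the closure of the simple braids. A dense open subset of $B_k$ lies in $Y$, so by Lemma~\ref{lem:sharp}(2) it remains to show that $\pi_1(B_k)$ has the same image as $\pi_1(B)$. We may assume $p>0$.

Take a Galois cover of $\cN_C$ that dominates the cover ordering the marked points. Let $W$ be a connected component of its pullback to $B$, and let $\bar W$ be the normalization of $\PP^1_R$ in $W$. We must show that $W_k$ is connected. The scheme $\bar W_k$ is connected, by properness, so it suffices to show that it is unibranch above each branch value.

Let $R[[z]]$ be the completed local ring at a ramification point of $\xi$, and let $\iota$ be its involution over $\PP^1_R$. Over this ring the marked points can be ordered. Two of them collide, producing a node with parameter $w=z-\iota(z)$. The completed local ring of $\bar W$ is therefore the normalization of $R[[z]][w^{1/e}]$ for some $e\mid n$. The reduction of $w$ generates the different. So it has order $1$, or order $2$ if $p=2$. In either case this order is prime to $e$, so adjoining an $e$th root of it to $k((z))$ gives a field. Thus $\bar W_k$ has one branch at this point.
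\end{proof}

\section{The main lemma}\label{S:main}

In this section we use only the properties of $\Gamma$ listed in Convention~\ref{conv} and Lemmas~\ref{lem:Delta}--\ref{lem:braids}.

\subsection{The group $G_\Gamma$}
Let $P\le\Mod(C,\mathbf x)$ be the pure braid group, and put $P_0=P\cap\SBr(C)$. By Lemma~\ref{lem:Delta}, $\Gamma\cap\Mod(\tilde C)$ is the preimage of a group of pure mapping classes of $(C,\mathbf x)$. Let $N$ be the intersection of that group with $P$. It has finite index in $P$. It is normalized by $\Gamma\cap\Stab(\tilde C)$, and hence by $\SBr(C)$.

Use a disk containing $\mathbf x$ to identify all the groups $\pi_1(C,x_i)$ with a single group $\pi$. Let $K$ be the kernel of the surjection $P\to\pi^d$. It is generated by the meridians of the diagonals in $C^d$, which are the squares of half-twists. Let $\bar N\le\pi^d$ be the image of $N$, and set
\[
\Lambda=\{y\in\pi:(y,y^{-1},1,\dots,1)\in\bar N\}.
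\]

\begin{lemma}\label{lem:Lambda}\
\begin{enumerate}
\item The set $\Lambda$ is a normal subgroup of finite index in $\pi$, and it is preserved by $\Gamma\cap\Stab(\tilde C)$.
\item If $a\subset\tilde C$ is nonseparating in $C$ and $T_a\in\Gamma$, then $\Lambda$ contains the conjugacy class of $a$.
\item The group $G_\Gamma:=\pi/\Lambda$ has exponent dividing $n$.
\item If $G_\Gamma=1$, then $P_0\subset KN$.
\end{enumerate}
\end{lemma}
\begin{proof}
Commutators of point-pushes with half-twists show that the image of $P_0$ contains every tuple with entries $z,z^{-1}$ in two positions and $1$ elsewhere. These tuples generate the group of all tuples whose homology classes sum to zero, and the image of $P_0$ lies in that group. So they generate the image of $P_0$. The group $\bar N$ is normalized by them and by permutations of the coordinates. This gives (4).

Suppose $(y,y'^{-1},1,\dots,1)\in\bar N$. Taking commutators with $(z,1,z^{-1},1,\dots)$ and $(1,z,z^{-1},1,\dots)$ shows that $\bar N$ contains $[y,z]$ and $[y',z]$, placed in any single coordinate, for all $z$. It follows that $\Lambda$ is a normal subgroup. It also follows that $y\in\Lambda$ whenever $y'$ is conjugate to $y$. So $\Lambda$ does not depend on the identification of the groups $\pi_1(C,x_i)$, and it is preserved by $\Gamma\cap\Stab(\tilde C)$. It has finite index because $\bar N$ does.

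For (2), let $c$ be an arc from $x_1$ to $x_2$ that crosses $a$ once. By Lemma~\ref{lem:braids}, the twist about $\sigma_c(a)$ lies in $\Gamma$. So $T_aT_{\sigma_c(a)}^{-1}\in N$. This braid pushes $x_1$ and $x_2$ around $a$ in opposite directions, and so $a\in\Lambda$.

For (3), a point-push around a simple loop $y$ is a product of two commuting twists or inverse twists. Its $n$th power lies in $N$, so $y^n\in\Lambda$. It remains to see that every element of $G_\Gamma$ is, up to conjugacy, represented by a simple closed curve. Choose admissible curves $a,b\subset F\cap\tilde C$ meeting once. Both lie in $\Lambda$, by (2) and Lemma~\ref{lem:core}. Hence every element of $G_\Gamma$ is represented by a loop $y$ in $C\setminus a$. Cut $C$ along $a$, drag one of the new boundary components around $y$, and reglue. This takes $b$ to a simple closed curve whose class is $by$ modulo conjugates of $a$. Its image in $G_\Gamma$ is that of $y$.
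\end{proof}

\subsection{Moving arcs}

\begin{lemma}\label{lem:arcs}
Assume $G_\Gamma=1$. Let $\alpha,\alpha'$ be arcs in $C$ from $x_1$ to $x_2$, and let $c$ be an arc from $x_2$ to $x_3$. Then some element of $N$ takes $\alpha$ to $\sigma_c^{2j}(\alpha')$ for some $j\in\Z$. The same holds for any labeling of the marked points.
\end{lemma}
\begin{proof}
\emph{Step 1: local relations.} Consider a disk containing four marked points. Its pure braid group has a homomorphism $\psi$ to $\Z^4$, which sends the square of a half-twist joining the $i$th and $j$th points to $\epsilon_i+\epsilon_j$. We claim that $\ker\psi\subset N$.

Since $\SBr(C)$ is transitive on such disks, we may take one that lies in $F$ apart from the caps on $\Delta_1,\dots,\Delta_4$. The square of a half-twist is the twist about a curve homologous to $\Delta_i+\Delta_j$. The $\Delta_i$ have winding number zero, so all these curves have the same winding number $\pm1$. By \eqref{eq:twist}, a braid $\beta$ changes the winding number of a curve or arc $\gamma\subset F$ by $\pm\langle\gamma,\sum\psi(\beta)_i\Delta_i\rangle$. So $\ker\psi$ preserves $\phi_F$, and the claim follows from Lemma~\ref{lem:core}.

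\emph{Step 2: the class of $\sigma_b^2$ in $K/(K\cap N)$ depends only on the endpoints of $b$.} Say $b$ joins $x_1$ to $x_2$. Sliding $b$ across another marked point takes place in a disk, and by Step 1 it does not change the class. Let $K'\le K$ consist of the braids that become trivial on forgetting all points but $x_1,x_2$. An element of $K'$ changes $b$ by a sequence of slides, so conjugation by $K'$ fixes the class.

Every generator $\sigma_{b'}^2$ of $K$ lies in $K'$, unless $b'$ joins $x_1$ to $x_2$. In that case it lies in $(K\cap N)K'$, by Step 1 and the identity
\[
\epsilon_1+\epsilon_2=(\epsilon_1+\epsilon_3)+(\epsilon_2+\epsilon_4)-(\epsilon_3+\epsilon_4).
\]
So conjugation by $K$ fixes the class. So does conjugation by $N$, because $[N,K]\subset K\cap N$. By Lemma~\ref{lem:Lambda}(4) the class is fixed by $P_0$, which is transitive on arcs from $x_1$ to $x_2$.

\emph{Step 3: conclusion.} We have shown that $K/(K\cap N)$ is abelian, with generators $[ij]$ satisfying $[ij]+[kl]=[ik]+[jl]$ for distinct indices. Since $d\ge5$, these relations express each $[2j]$, and then each $[1j]$, in terms of $[12]$, $[23]$, and the $[ij]$ with $i,j\ge3$. The class $[23]$ is represented by $\sigma_c^2$. The others have representatives that fix $\alpha'$.

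Choose $\beta\in P_0$ with $\beta\alpha=\alpha'$, and write $\beta=\kappa^{-1}\nu$ with $\kappa\in K$ and $\nu\in N$. Then write $\kappa=\nu'\sigma_c^{2j}\kappa'$, where $\nu'\in N$ and $\kappa'$ fixes $\alpha'$. We obtain $\nu'^{-1}\nu\,\alpha=\sigma_c^{2j}(\alpha')$.
\end{proof}

The next statement corresponds to \cite[Lemma 7.1]{BS25}.

\begin{lemma}[Main Lemma]\label{lem:main}
Assume $G_\Gamma=1$. Let $a\subset E$ be a simple closed curve that meets $\bigcup\Delta_i$ in two points, on distinct components. Let $c\subset\tilde C$ be an arc from one of these components to a third one. Then $\Gamma$ contains the twist about $\sigma_c^{2j}(a)$ for some $j\in\Z$.
\end{lemma}

Here $\sigma_c^2$ denotes the twist about the curve in $\tilde C$ that encloses $c$ and its two boundary components.

\begin{proof}
Choose a curve $b\subset F$ that crosses $\Delta_1$ and $\Delta_2$ once each, and no other $\Delta_i$. A curve enclosing $\Delta_2$ and $\Delta_3$ has winding number $\pm1$, and its algebraic intersection with $b$ is $\pm1$. So after twisting about it we may take $b$ admissible. Then $T_b\in\Gamma$.

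By Lemma~\ref{lem:braids}, an element of $\Gamma\cap\Stab(\tilde C)$ moves $b$ to a curve whose arc in $(D,\mathbf x)$ is that of $a$. By Lemma~\ref{lem:arcs}, an element of $\Gamma\cap\Mod(\tilde C)$ then makes its arc in $(C,\mathbf x)$ agree with that of $\sigma_c^{2j}(a)$. The two curves now differ by twists about the $\Delta_i$, and these lie in $\Gamma$.
\end{proof}

\subsection{Filling the surface}

\begin{proposition}\label{prop:spin}
If $G_\Gamma=1$, then $\Gamma$ is a spin mapping class group.
\end{proposition}
\begin{proof}
By Theorem~\ref{thm:PS} and Lemma~\ref{lem:core}, the subsurface $F$ is built from an assemblage whose twists lie in $\Gamma$. We extend this assemblage, keeping the intersections of the current subsurface $S$ with $\tilde C$ and with $\tilde D$ connected.

Suppose that some $\Delta_i$ is disjoint from $S$. Choose a path outside $S$ that runs from $\partial S\cap\tilde C$ to $\partial S\cap\tilde D$, crossing $\Delta_i$ once and no other $\Delta_j$. Close it up inside $S$, through $\Delta_1$, to a simple closed curve $a$. Apply Lemma~\ref{lem:main} with an arc $c\subset S\cap\tilde C$. The twist $\sigma_c^2$ is supported in $S$, so the resulting curve still meets $S$ in a single arc, and we add it to the assemblage. Now $\Delta_i$ meets the enlarged subsurface in a single arc, and we add it too, using Lemma~\ref{lem:Delta}.

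Once $S$ contains every $\Delta_i$, each complementary component lies in $\tilde C$ or in $\tilde D$. If one of them is not a disk, choose a nonseparating properly embedded path in it. Close this path up inside $S$ to a simple closed curve that crosses only $\Delta_1$ and $\Delta_2$, once each, and apply Lemma~\ref{lem:main} as before. After finitely many steps the complement is a union of disks. Theorem~\ref{thm:assemblage} and Lemma~\ref{lem:over} complete the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{S:proof}

\subsection{Descending to $X$}

\begin{lemma}\label{lem:descend}
The group $G=G_\Gamma$ is a quotient of $\pi_1(X)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:Lambda}(3), $G$ has exponent dividing $n$. So the finite set
\[
\Omega=\coprod_i\Hom(\pi_1(C,x_i),G)
\]
is the fiber of an \'etale cover of $\cN_C$. Over smooth curves, this cover parameterizes $G$-torsors with a trivialization at one marked point. Let $\Omega_0\subset\Omega$ be the set of surjections with kernel $\Lambda$.

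Every element of $\Theta$ has the same image in $Q\times\Sym(\Omega)$ as some element of $\Stab(\tilde C)$. That element then lies in $\Gamma$. By Lemma~\ref{lem:Lambda}(1), $\Theta$ preserves $\Omega_0$. Thus $\Omega_0$ defines an \'etale cover of $Y^\sharp$.

Consider a point of $Y$ with $s\ne0$ at which the member of $|L_1|$ has a node. Since $L$ separates points, Lemma~\ref{lem:sharp}(3) applies to this node. Its factor $\mu_n$, transported to the basepoint within $Y^\sharp$, is therefore a subgroup of $\Theta$. In $\pi_1(\cM_\Delta)$ this subgroup is conjugate to the one generated by the twist about a nonseparating curve of $\tilde C$. Approximating the conjugating element, we find a nonseparating $a\subset\tilde C$ such that $\langle T_a\rangle$ and this $\mu_n$ have the same image in $Q\times\Sym(\Omega)$. Then $T_a\in\Gamma$, so $a\in\Lambda$ by Lemma~\ref{lem:Lambda}(2). Hence $T_a$, and with it $\mu_n$, acts trivially on $\Omega_0$.

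Take a pencil as in Lemma~\ref{lem:pencils}(2). Over the locus of smooth members, the $G$-torsors trivialized at the base point $x$ form a finite \'etale cover. Choose a component whose general points lie in $\Omega_0$. We have just shown that it is unramified at the nodal members. Since $\PP^1_k$ is simply connected, this component is a section.

Let $\tilde X$ be the blowup of the base locus. Pointed torsors have no automorphisms, so the section gives a connected $G$-torsor on the union of the smooth fibers of $\tilde X\to\PP^1$. It is trivial along the exceptional curve over $x$. Its ramification along a nodal fiber is tame, since $p\nmid|G|$. That fiber is irreducible, and it meets the exceptional curve transversely at a smooth point. By Abhyankar's lemma, the torsor is unramified along it. By purity the torsor extends to $\tilde X$, and $\pi_1(\tilde X)=\pi_1(X)$.
\end{proof}

\subsection{Invariant spin structures}

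\begin{lemma}\label{lem:root}
If $r'\mid n$ and $\Gamma_L(n)$ fixes an $r'$-spin structure, then $r'\mid r$.
\end{lemma}
\begin{proof}
Take a pencil as in Lemma~\ref{lem:pencils}(3), with total space $\tilde X$ and exceptional curves $B_i$. The fixed spin structure is a rational point of the Picard scheme of the generic fiber. This fiber has a rational point, so the spin structure is represented by a line bundle, which extends to $\tilde X$. All fibers are integral, so in additive notation
\[
\omega_X+L=r'\Bigl(A+\sum a_iB_i\Bigr)+c\Bigl(L-\sum B_i\Bigr)
\]
for some $A\in\Pic(X)$ and integers $a_i,c$. Comparing coefficients of $B_1$ gives $c=r'a_1$. Hence $\omega_X+L=r'(A+a_1L)$. The set of integers dividing an element of an abelian group is closed under least common multiples, so $r'\mid r$.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By adjunction, a root of $\omega_X\otimes L$ restricts to a spin structure on every member of $U_L$. So $\Gamma_L(n)\le\Pi_g(n)[\phi]$, and $\Gamma\le\Mod(E)[\phi]$.

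Suppose that $\pi_1(X)$ has no nontrivial finite quotient of exponent dividing $n$. Then $G_\Gamma=1$ by Lemmas~\ref{lem:Lambda}(3) and~\ref{lem:descend}. By Proposition~\ref{prop:spin}, $\Gamma=\Mod(E)[\phi']$ for some $r'$-spin structure $\phi'$. Since $\Gamma$ contains all $n$th powers of twists, \eqref{eq:twist} gives $r'\mid n$. The closure of $\Gamma$ in $\Pi_g(n)$ contains $\Gamma_L(n)$, which therefore fixes $\phi'$. By Lemma~\ref{lem:root}, $r'\mid r$.

On the other hand, $\Gamma$ contains all $r'$th powers of twists and fixes $\phi$. So $r\mid r'$, and $r'=r$. Every $\phi'$-admissible curve is $\phi$-admissible, so $\phi'=\phi$. Thus $\Gamma_L(n)$ and $\Pi_g(n)[\phi]$ have the same image in $Q$. As $Q$ ranges over a cofinal family of finite quotients, the two closed subgroups are equal.

Conversely, let $G\ne1$ be a finite quotient of $\pi_1(X)$ of exponent dividing $n$. Every curve in the family over $Z$ maps to $X$, and so inherits a $G$-torsor. On a smooth member this torsor is connected, being an ample divisor on a connected surface. We obtain a surjection $\theta\colon\pi_1(E)\to G$ whose conjugacy class is fixed by $\Gamma_L(n)$. An \'etale torsor on $E_0$ extends uniquely to the universal deformation of $E_0$ over $R$, so $\theta$ comes from the torsor on $E_0$. The tail of $E_0$ is contracted in $X$, so $\theta$ is trivial on $F$.

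Choose a subsurface $F'\subset F$ of genus $2$ with one boundary component, and a simple closed curve $y$ outside $F'$ with $\theta(y)\ne1$. In $F'$ choose curves $e,b$ meeting once. Let $a$ be a band sum of $y$ and $e$ along a path that avoids $b$. The winding number of $e$ is at our disposal, so we may make $a$ admissible for $\phi$. Then $T_a\in\Mod(E)[\phi]$. But $\theta(b)=1$, while $\theta(T_a(b))$ is conjugate to $\theta(y)^{\pm1}$. So $T_a$ does not fix the conjugacy class of $\theta$, and $\Gamma_L(n)\ne\Pi_g(n)[\phi]$.
\end{proof}

\end{document}
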